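\documentclass[11pt,fleqn]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Multiplicity results and a Weyl law for harmonic maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every closed Riemannian manifold of dimension $n \ge 3$ admits infinitely many geometrically distinct stationary harmonic maps into the round sphere $S^k$, for each $k \ge 3$. They are smooth when $n \le \min\set{k,5}$. This answers a question of Karpukhin and Stern, who obtained one nonconstant map. The energies of our maps are the levels at which the $\Z_2$-cohomological index of the sublevel sets of the Dirichlet energy increases, and we prove that they obey a Weyl law. The main step is a Hardt--Lin projection for odd families of maps, with a cost that grows at the optimal rate in the number of parameters.
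\end{abstract}

\section{Introduction and main results}

For a closed connected Riemannian manifold $M$ of dimension $n \ge 3$ and a closed connected submanifold $N$ of $\R^L$, the Dirichlet energy is the functional
\[
E(u) = \frac12 \int_M |du|^2, \quad u \in W^{1,2}(M,N) = \set{u \in W^{1,2}(M,\R^L) : u(x) \in N \text{ a.e.}}.
\]
Its critical points are the harmonic maps from $M$ to $N$. Their existence theory goes back to Eells and Sampson \cite{ES} for targets of nonpositive curvature, and to Sacks and Uhlenbeck \cite{SaU} for two-dimensional domains. Partial regularity was proved for minimizers in Schoen and Uhlenbeck \cite{ScU}, and for stable stationary maps in Hsu \cite{Hs}, Lin and Wang \cite{LW} and Li \cite{Li}. We are mainly interested in the unit sphere $N = S^k \subset \R^{k+1}$, for which the problem is
\begin{equation} \label{eq:hm}
- \Delta u = |du|^2\, u, \quad |u| = 1 \quad \text{on } M.
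\end{equation}
A map $u \in W^{1,2}(M,N)$ is weakly harmonic if $\int_M \langle du,d\varphi\rangle = 0$ for all bounded $\varphi \in W^{1,2}(M,\R^L)$ with $\varphi(x) \in T_{u(x)}N$ a.e. It is stationary harmonic if it is also critical under reparametrizations of $M$. Its Morse index is the index of the second variation of $E$ on this space of fields $\varphi$. It is stable if the Morse index is zero, and locally stable if it is stable near each point for compactly supported $\varphi$.

Infinitely many solutions of \eqref{eq:hm} are known when $M$ has special structure. If its first Betti number is positive, harmonic $1$-forms with integer periods give maps into a great circle. For certain round spheres, Bizo\'n and Chmaj \cite{BC} and Corlette and Wald \cite{CW} found infinite families by reduction to an ordinary differential equation. For arbitrary $M$, Karpukhin and Stern \cite{KS} proved that there is a nonconstant stationary harmonic map into $N$ whenever $\pi_l(N) \ne 0$ for some $l \ge 3$ and
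\begin{equation} \label{eq:nostable}
\text{every stable harmonic map } S^2 \to N \text{ is constant}.
\end{equation}
This covers $S^k$ for $k \ge 3$. They asked how many geometrically distinct harmonic maps a given closed manifold admits into such a sphere (see \cite[Section 1.5]{KS}). Further harmonic maps into spheres arise from the optimization of higher eigenvalues (see Vinokurov \cite{Vi}), but there the dimension of the target is not prescribed.

Here we show that the number is always infinite. The functional $E$ is even, but the pointwise constraint leaves no linear subspaces on which to base a symmetric minimax scheme. Perera, Squassina and Yang \cite{PSY} met a similar lack of eigenspaces for the fractional $p$-Laplacian. They worked instead with sublevel sets, measured by the $\Z_2$-cohomological index of Fadell and Rabinowitz \cite{FR}. An odd map that does not raise the functional then let them replace a sublevel set by a compact set of the same index (see also Degiovanni and Lancelotti \cite{DL}). We take this idea as our starting point.

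Let $A$ be a metric space with a free continuous involution, written $y \mapsto -y$. Let $\alpha \in H^1(A/\Z_2;\Z_2)$ be the class of the double cover $A \to A/\Z_2$ in Alexander--Spanier cohomology. The index of $A$ is
\[
i(A) = \sup \set{m \ge 1 : \alpha^{m-1} \ne 0}, \qquad i(\emptyset) = 0.
\]
We assume throughout that
\begin{equation} \label{eq:N}
N \text{ is simply connected}, \qquad N = -N, \qquad 0 \notin N.
\end{equation}
We give the sublevel sets
\[
E^c = \set{u \in W^{1,2}(M,N) : E(u) \le c}
\]
the topology of $L^2$, in which they are compact, and put
\begin{equation} \label{eq:omega}
\omega_j(M) := \inf \set{c : i(E^c) > j}, \quad j \ge 1.
\end{equation}
It is not evident that these numbers are finite. For instance, a symmetric set of continuous maps into $S^k$ has index at most $k + 1$ in the uniform topology, as one sees by evaluating at a point. Our results are the following.

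\begin{theorem} \label{thm:main}
Let $n \ge 3$ and assume \eqref{eq:N}.
\begin{enumerate}
\item[$(i)$] Each $\omega_j(M)$ is finite, and $\omega_j(M) \to \infty$ as $j \to \infty$.
\item[$(ii)$] If \eqref{eq:nostable} holds, then for each $j$ there is a stationary harmonic map $u_j : M \to N$ with $E(u_j) = \omega_j(M)$ and Morse index at most $j$. It is locally stable, and smooth outside a closed set of Hausdorff dimension at most $n - 3$.
\end{enumerate}
\end{theorem}

\begin{theorem} \label{thm:weyl}
Let $n \ge 3$ and assume \eqref{eq:N}. There is a constant $a(n,N) \in (0,\infty)$, independent of $M$, such that
\[
\lim_{j \to \infty}\, \omega_j(M)\, j^{-2/n} = a(n,N) \vol(M)^{(n-2)/n}.
\]
\end{theorem}

Maps of different energies are not related by isometries of the domain and the target, so the question above has the following answer.

\begin{corollary} \label{cor}
For every closed connected $M$ of dimension $n \ge 3$ and every $k \ge 3$, there are infinitely many geometrically distinct stationary harmonic maps $M \to S^k$. For each $\eta > 0$ and all sufficiently large $c$, one of them has energy in $[c,(1 + \eta)\, c]$. Their singular sets have dimension at most $n - 1 - \min\set{k,5}$, and they are smooth if $n \le \min\set{k,5}$.
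\end{corollary}

The regularity statement is the theorem of Lin and Wang \cite{LW} applied to locally stable maps, as in \cite[Corollary 1.3]{KS}. By the recent preprint of Li \cite{Li}, the number $5$ can be replaced by $6$.

The lower bound of order $j^{2/n}$ is easy. Let $N = S^k$, and let $\varphi_0, \varphi_1, \dots$ be the eigenfunctions of $- \Delta$ on $M$, with eigenvalues $0 = \lambda_0 < \lambda_1 \le \cdots$. If $i(E^c) > (k + 1)\, j$, then the odd map $u \mapsto \big(\int u \varphi_l\big)_{l < j} \in \R^{(k+1)j}$ has a zero in $E^c$. Hence
\[
\omega_{(k+1)j}(M) \ge \frac12\, \lambda_j \vol(M).
\]
The work lies in the upper bounds.

\begin{remark}
A closed manifold $(N,g_N)$ with a free isometric involution $\iota$ always has an isometric embedding under which $\iota$ becomes $z \mapsto -z$. Take a smooth injective map $f$ into a unit sphere with $f \circ \iota = -f$, by normalizing a generic odd map into a space of large dimension. For small $r$, the tensor $g_N - r^2 \langle df,df \rangle$ is a metric on $N/\iota$. It is induced by an immersion $v$ into a sphere of radius $r$: apply Nash's theorem \cite{Na} and wrap each coordinate axis around a small circle. Then $f \otimes v$ is the required embedding.

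Consequently, by passing to the universal cover, we get stationary harmonic maps of unbounded energy into every closed manifold that satisfies \eqref{eq:nostable} and has a finite fundamental group of even order. An example is $\R\mathrm{P}^3$ with any metric of positive Ricci curvature (see \cite[Section 1.1]{KS} for \eqref{eq:nostable}). For $N = S^2$, Theorems \ref{thm:main}$(i)$ and \ref{thm:weyl} apply, but \eqref{eq:nostable} fails.
\end{remark}

\begin{remark}
Theorem \ref{thm:weyl} is the analog of the Weyl law for the volume spectrum. That law is due to Liokumovich, Marques and Neves \cite{LMN} in codimension one, and was extended to higher codimension in Guth and Liokumovich \cite{GL}, Staffa \cite{St} and \cite{Wk}. Other Weyl laws based on the cohomological index were obtained in Gaspar and Guaraco \cite{GG} and Mazurowski \cite{Ma}. The limit for cubes and the lower bound for $M$ in Section \ref{sec:weyl} follow \cite{LMN}. The new ingredients are Proposition \ref{prop:proj} and Lemma \ref{lem:wrinkle}, which let us construct and glue families of maps under the constraint $u \in N$.
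\end{remark}

\section{An abstract critical point theorem}

The sets $E^c$ are compact only in a weak topology, and $W^{1,2}(M,N)$ is not a Hilbert manifold. In this section we replace the sublevel sets by finite polyhedra, and relate the levels \eqref{eq:omega} to critical points of a penalized functional. We use these facts about the index.

\begin{proposition}[Fadell--Rabinowitz \cite{FR}] \label{prop:index}
\leavevmode
\begin{enumerate}
\item[$(i_1)$] An odd continuous map $A \to B$ forces $i(A) \le i(B)$.
\item[$(i_2)$] A compact symmetric set $A \not\ni 0$ in a Banach space has finite index, and its closed $r$-neighborhood has the same index for small $r > 0$.
\item[$(i_3)$] $i(A \cup B) \le i(A) + i(B)$ for closed symmetric sets $A$ and $B$.
\item[$(i_4)$] $i(S^j) = j + 1$.
\end{enumerate}
\end{proposition}

By a {\em $j$-complex} we mean a finite simplicial complex $X$ of dimension at most $j$, with a free simplicial involution, such that $i(X) > j$. The sphere $S^j$, symmetrically triangulated, is an example.

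Let $H$ be a Hilbert space that is compactly embedded in a Banach space $Y$. Let $E : H \to [0,\infty)$ be even, convex and continuous, and let $V : Y \to [0,\infty)$ be even and continuous with $V(0) > 0$. Assume that the sublevel sets of $E + V$ are bounded in $H$. Then
\[
E^c = \set{u \in H : V(u) = 0,\ E(u) \le c}
\]
is a compact symmetric subset of $Y \setminus \set{0}$. Define $\omega_j$ as in \eqref{eq:omega}, using the topology of $Y$, and let $E_\eps = E + \eps^{-2}\, V$.

\begin{theorem} \label{thm:abstract}
\leavevmode
\begin{enumerate}
\item[$(i)$] If $c > \omega_j$ and $\sigma > 0$, there are a $j$-complex $X$ and an odd continuous map $X \to H,\ y \mapsto v_y$, with values in the convex hull of $E^c$, such that $E(v_y) \le c$ and $V(v_y) \le \sigma$ for all $y$.
\item[$(ii)$] Suppose that for every $\sigma > 0$ there are a $j$-complex $X$ and an odd map $v : X \to H$, continuous into $Y$, with $E(v_y) \le c + \sigma$ and $V(v_y) \le \sigma$ for all $y$. Then $\omega_j \le c$.
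\item[$(iii)$] Suppose that $\omega_j < \infty$, and that each $E_\eps$ is of class $C^2$ on $H$, satisfies the Palais--Smale condition, and has Fredholm Hessians. Then for small $\eps$ it has a critical point $u_\eps$ of Morse index at most $j$, and $E_\eps(u_\eps) \to \omega_j$ as $\eps \to 0$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(i)$ Let $0 < r < \dist_Y(0,E^c)$. Cover $E^c$ by the open $r$-balls of $Y$ centered at the points of a finite symmetric set $Z \subset E^c$, and let $X'$ be the nerve of this family of balls. No simplex contains both $z$ and $-z$, so the involution of $X'$ is free. The functions $(r - \norm{u - z}_Y)^+$, divided by their sum, define an odd continuous map $E^c \to X'$. Hence $i(X') > j$. Restriction to the $j$-skeleton is injective on $H^j(X'/\Z_2;\Z_2)$, so the $j$-skeleton $X$ of $X'$ is a $j$-complex.

Let $v$ send each vertex $z$ to $z \in H$ and be affine on simplices. Then $E(v_y) \le c$ by convexity, and $\dist_Y(v_y,E^c) \le 2r$. Since $V$ is continuous and vanishes on the compact set $E^c$, we have $V(v_y) \le \sigma$ if $r$ is small.

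$(ii)$ A sequence with $\limsup E(u_l) \le c$ and $V(u_l) \to 0$ is bounded in $H$, so a subsequence converges in $Y$ to a point of $E^c$. By $(i_1)$ and $(i_2)$, it follows that
\begin{equation} \label{eq:nbhd}
i\big(\set{u \in H : E(u) \le c + \sigma,\ V(u) \le \sigma}\big) \le i(E^c) \quad \text{for small } \sigma,
\end{equation}
in the topology of $Y$. The hypothesis now gives $i(E^c) > j$.

$(iii)$ Let $O_\eps^c = \set{u \in H : E_\eps(u) < c}$, with the topology of $H$. Take $\eps$ so small that $E_\eps(0) > \omega_j + 1$, and set
\[
c_\eps = \inf \set{c < E_\eps(0) : i(O_\eps^c) > j}.
\]
Part $(i)$ gives $c_\eps \le \omega_j$. If $c < \omega_j$, then $i(O_\eps^c) \le j$ for small $\eps$ by \eqref{eq:nbhd}. So $c_\eps \to \omega_j$.

Suppose that no critical point at the level $c_\eps$ has Morse index at most $j$. The Morse index is lower semicontinuous. So, by the Palais--Smale condition, there is $\mu \in (0,1/3)$ such that all critical points with $|E_\eps - c_\eps| \le 3\mu$ have Morse index greater than $j$. They form a compact set. Apply the Marino--Prodi perturbation \cite{MP} near this set, on the Hilbert manifold $(H \setminus \set{0})/\Z_2$. We obtain an even $C^2$-functional $\Phi$ that satisfies the Palais--Smale condition and $|\Phi - E_\eps| < \mu/2$, and whose critical points with $|\Phi - c_\eps| \le 2\mu$ are nondegenerate and of Morse index greater than $j$.

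Choose regular values $a \in (c_\eps - 2\mu,c_\eps - \mu)$ and $b \in (c_\eps + \mu,c_\eps + 2\mu)$. Up to homotopy, $\set{\Phi \le b}/\Z_2$ is obtained from $\set{\Phi \le a}/\Z_2$ by attaching cells of dimension greater than $j$, so restriction is injective on $H^j$. Since $\set{\Phi \le b} \supset O_\eps^{c_\eps + \mu/2}$ has index greater than $j$, so does $\set{\Phi \le a} \subset O_\eps^{c_\eps - \mu/2}$. This contradicts the definition of $c_\eps$.
\end{proof}

\begin{remark}
Part $(i)$ plays the role of the compact subset of a sublevel set constructed in \cite[Section 3]{PSY}. Here we need a bound on its dimension as well. The Morse index argument in $(iii)$ is that of Lazer and Solimini \cite{LS}.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}

Write $d_N = \dist(\cdot,N)$. As in \cite[Section 2.1]{KS}, fix a smooth potential $W : \R^L \to [0,\infty)$ that equals $d_N^2$ near $N$, equals $|z|^2$ outside a large ball, and is positive off $N$. It is comparable to $d_N^2$. Averaging $W(z)$ and $W(-z)$, we may take it even. We use Theorem \ref{thm:abstract} with
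\[
H = W^{1,2}(M,\R^L), \qquad Y = L^2(M,\R^L), \qquad V(u) = \int_M W(u).
\]
Then $E_\eps$ is a Ginzburg--Landau functional. It is of class $C^2$ because $D^2 W$ is bounded and continuous. It is coercive, and its gradient is a compact perturbation of the identity. So it satisfies the Palais--Smale condition and has Fredholm Hessians. The passage to the limit $\eps \to 0$ is provided by the following known result.

\begin{proposition}[Karpukhin--Stern {\cite[Section 2]{KS}}] \label{prop:KS}
Assume \eqref{eq:nostable}. Let $\eps_l \to 0$, and let $u_l$ be critical points of $E_{\eps_l}$ with bounded energies and Morse indices at most $j$. Then a subsequence converges strongly in $W^{1,2}$ to a stationary harmonic map $u : M \to N$, and $E_{\eps_l}(u_l) \to E(u)$ along it. The map $u$ has Morse index at most $j$, is locally stable, and is smooth outside a closed set of Hausdorff dimension at most $n - 3$.
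\end{proposition}

It remains to produce odd families of $N$-valued maps with controlled energy. From now on, $C, C_1, C_2$ denote constants that depend only on $n$ and $N \subset \R^L$. Let $B_r$ be the closed ball of radius $r$ about $0$ in $\R^L$, and let $\Lambda = \max_{z \in N} |z|$. Fix $h_0 \in (0,1]$ such that all balls of radius at most $h_0$ in $M$ are $2$-bi-Lipschitz to Euclidean balls of the same radius.

Given a $j$-complex $X$, we call a triple $(w,\beta,\rho)$ {\em admissible} if
\begin{itemize}
\item $\rho : M \to (0,h_0]$ is $1$-Lipschitz;
\item $w : X \times M \to B_\Lambda$ is continuous and odd in $y \in X$, and each $w_y = w(y,\cdot)$ is Lipschitz with $|dw_y| \le 1/\rho$ a.e.;
\item $\beta : X \times M \to [0,1]$ is continuous and even in $y$, and $\beta = 1$ wherever $w \notin N$.
\end{itemize}

\begin{proposition} \label{prop:proj}
Let $(w,\beta,\rho)$ be admissible, let $h = \max \rho$, and let $U \subset M$ be open. Then there is an odd map $X \to W^{1,2}(U,N),\ y \mapsto u_y$, continuous into $L^2$, such that $u_y = w_y$ a.e.\ on $U \cap \set{w_y \in N}$ and
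\[
\int_U |du_y|^2 \le C \int_U \left(|dw_y|^2 + \frac{\beta_y}{\rho^2}\right) + C j\, h^{n-2} \quad \forall y \in X.
\]
\end{proposition}

The proof rests on three lemmas. The first is an odd version of the singular retraction of Hardt and Lin \cite[Section 6]{HL}. For $N = S^k$ one can take $\Sigma = \set{0}$ and $\pi(z) = z/|z|$.

\begin{lemma} \label{lem:retract}
Let $D = [- \Lambda - 1,\Lambda + 1]^L$. There are a nonempty compact symmetric set $\Sigma \subset D \setminus N$, contained in finitely many affine subspaces of codimension $3$, and an odd locally Lipschitz retraction $\pi : D \setminus \Sigma \to N$ such that $|d\pi| \le C/d_\Sigma$, where $d_\Sigma = \dist(\cdot,\Sigma)$.
\end{lemma}

\begin{proof}
Divide $D$ into congruent closed cubes, one of which is centered at $0$. No face of dimension less than $L$ is invariant under $z \mapsto -z$. Let $P$ be the union of the cubes that meet $N$. If the cubes are small, the nearest point projection onto $N$ is smooth and odd on $P$, and we take it as $\pi$ there. Since $N$ is connected and simply connected, it extends to an odd Lipschitz map into $N$ on the union of $P$ and the $2$-skeleton, one antipodal pair of faces at a time.

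Extend it successively over the remaining faces of dimensions $3, \dots, L$, homogeneously of degree zero about their centers. In a cube not contained in $P$, let $\Sigma$ consist of the points that share at least three coordinates with the center. The extension is defined off $\Sigma$, and $\Sigma \cap N = \emptyset$.

Rescale such a cube to $[-1,1]^L$. By symmetry it is enough to consider the region $0 \le z_1 \le \dots \le z_L$. There the extension is a Lipschitz map composed with
\[
z \mapsto (z_1/z_{l+1},\dots,z_l/z_{l+1},1,\dots,1)
\]
for some $2 \le l < L$. Hence $|d\pi| \le C/z_3 \le C/d_\Sigma$.
\end{proof}

Fix $\delta \in (0,1]$ with $\dist(N,\Sigma) \ge 3\delta$. For $0 < \tau \le \delta$, let
\[
\pi_\tau = \min\set{1,d_\Sigma/\tau}\, \pi, \qquad \pi_\tau = 0 \text{ on } \Sigma.
\]
This is an odd $C/\tau$-Lipschitz map $D \to B_\Lambda$. It fixes $N$ pointwise and sends $\set{d_\Sigma \ge \tau}$ into $N$.

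Hardt and Lin project a single map after a translation found by averaging. Such a choice is not continuous in the parameter $y$. We will use many local translations instead. The next lemma chooses them continuously, so that for each $y$ at most $j$ of them are bad. The interpolation in its proof goes back to Antosiewicz and Cellina \cite{AC}, and a similar count underlies the bend-and-cancel construction of Guth \cite{Gu}.

\begin{lemma} \label{lem:select}
Let $X$ be a $j$-complex, let $A > 0$, and let $f_1, \dots, f_m : X \times B_\delta \to [0,A]$ be continuous with $f_q(-y,-b) = f_q(y,b)$. Then there are odd continuous maps $b_q : X \to B_\delta$ such that
\[
\sum_{q=1}^m f_q(y,b_q(y)) \le \sum_{q=1}^m\, \min_{b \in B_\delta} f_q(y,b) + (j + 1)\, A \quad \forall y \in X.
\]
\end{lemma}

\begin{proof}
Subdivide $X$ barycentrically until $|f_q(y,b) - f_q(y',b)| \le A/(2m)$ for all $q$ and $b$ whenever $y$ and $y'$ lie in a common simplex. For each vertex $v$ choose a minimizer $b_{q,v}$ of $f_q(v,\cdot)$, with $b_{q,-v} = - b_{q,v}$. Order the pairs $\set{v,-v}$ linearly. The involution is free, so this orders the vertices of every simplex.

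Let $y = t_0 v_0 + \dots + t_l v_l$ in barycentric coordinates, with $v_0 < \dots < v_l$. Cut $[0,1]$ into consecutive intervals of lengths $t_0, \dots, t_l$, and let $\gamma_y$ be the step function that takes the values $v_0, \dots, v_l$ on them. Set
\[
b_q(y) = m \int_{(q-1)/m}^{q/m} b_{q,\gamma_y(t)}\, dt \in B_\delta.
\]
Vertices with weight zero do not contribute, so $b_q$ is well defined and continuous. It is also odd.

Since $\gamma_y$ has at most $j$ jumps, it is constant on the open interval $((q-1)/m,q/m)$ for all but at most $j$ values of $q$. If it equals $v$ there, then
\[
f_q(y,b_q(y)) \le \min f_q(v,\cdot) + \frac{A}{2m} \le \min f_q(y,\cdot) + \frac{A}{m}.
\]
Each of the other terms is at most $A$.
\end{proof}

\begin{lemma} \label{lem:step}
There is $R = R(n,N) \ge 2$ with the following property. Let $(w,\beta,\rho)$, $h$ and $U$ be as in Proposition \ref{prop:proj}. Then there is an admissible triple $(w',\beta',\rho/R)$ such that $w' = w$ wherever $w \in N$, and
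\begin{equation} \label{eq:step}
\int_U \frac{\beta'_y}{(\rho/R)^2} \le \frac12 \int_U \frac{\beta_y}{\rho^2} + C j\, h^{n-2} \quad \forall y \in X.
\end{equation}
\end{lemma}

\begin{proof}
Choose a maximal family of points $x_q \in M$ such that the open balls of radii $\rho(x_q)/20$ about them are disjoint. The family is finite. Since $\rho$ is $1$-Lipschitz, the concentric balls of radii $\rho(x_q)/8$ cover $M$. Let $O_q$ be the concentric open ball of radius $\rho(x_q)/4$. On it we have $3/4 \le \rho/\rho(x_q) \le 5/4$.

By comparing volumes, each $O_q$ meets fewer than $\kappa = \kappa(n)$ of the others. So the indices can be split into classes $J_1, \dots, J_\kappa$ such that the balls $O_q$ within a class are disjoint. Take a Lipschitz partition of unity $\phi_q$ with $\phi_q = 0$ off $O_q$ and $\sum_q |d\phi_q| \le C/\rho$. At each point some $\phi_q$ is at least $1/\kappa$.

Let $\tau \in (0,\delta]$, to be fixed below, and define even functions on $\R^L$ by
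\[
\chi = \min\set{1,d_N/\delta}, \qquad \zeta = \min\set{1,(2 - d_\Sigma/\tau)^+}.
\]
Given odd continuous maps $b_q : X \to B_\delta$, put $b(y,x) = \sum_q \phi_q(x)\, b_q(y) \in B_\delta$ and
\[
w' = \pi_\tau\big(w - \chi(w)\, b\big), \qquad \beta' = \beta\, \zeta(w - b).
\]
These are continuous, $w'$ is odd in $y$, and $\beta'$ is even in $y$. Moreover $|dw'_y| \le C_1/(\tau \rho)$ for some $C_1 \ge 2$, and we set $R = C_1/\tau$.

Where $w \in N$ we have $w' = w$. At a point where $w' \notin N$, we therefore have $\beta = 1$ and $d_\Sigma(w - \chi(w)\, b) < \tau \le \delta$. Since $\dist(N,\Sigma) \ge 3\delta$, this forces $\chi(w) = 1$, and so $\beta' = 1$. Thus $(w',\beta',\rho/R)$ is admissible for every choice of the $b_q$.

We choose them by the method of conditional expectations. First let the $b_q$ be independent random vectors, uniformly distributed in $B_\delta$, and consider
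\[
G(y) = \int_U \frac{\beta_y}{\rho^2}\; \zeta\Big(w_y - \sum_q \phi_q\, b_q\Big).
\]
For fixed $x$, the vector $\sum_q \phi_q(x)\, b_q$ has a density bounded by $1/\vol(B_{\delta/\kappa})$. The support of $\zeta$ has volume at most $C \tau^3$. Hence the expectation $G_0(y)$ of $G(y)$ satisfies
\[
G_0(y) \le C_2\, \tau^3 \int_U \frac{\beta_y}{\rho^2}.
\]

Suppose that the $b_q$ with $q \in J_1 \cup \dots \cup J_{s-1}$ have been replaced by odd continuous functions of $y$, and let $G_{s-1}(y)$ be the expectation of $G(y)$ over the remaining variables. Take instead the expectation over the classes $J_{s+1}, \dots, J_\kappa$ only. The balls $O_q$ with $q \in J_s$ are disjoint, so the result has the form
\[
f_0(y) + \sum_{q \in J_s} f_q(y,b_q),
\]
where $f_q$ is the contribution of $U \cap O_q$ to the integral. The $f_q$ are continuous, and $f_q(-y,-b_q) = f_q(y,b_q)$ because the uniform distribution is symmetric. Also
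\[
0 \le f_q \le \int_{O_q} \rho^{-2} \le C h^{n-2}.
\]
A minimum does not exceed an average, so Lemma \ref{lem:select} gives odd continuous maps $b_q,\ q \in J_s$, for which $G_s(y) \le G_{s-1}(y) + C j\, h^{n-2}$. After $\kappa$ steps,
\[
\int_U \frac{\beta'_y}{\rho^2} = G_\kappa(y) \le C_2\, \tau^3 \int_U \frac{\beta_y}{\rho^2} + C j\, h^{n-2}.
\]
Multiply by $R^2 = C_1^2/\tau^2$ and fix $\tau$ with $C_1^2\, C_2\, \tau \le 1/2$ to get \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:proj}]
Starting from $(w,\beta,\rho)$ and iterating Lemma \ref{lem:step}, we get admissible triples $(w^l,\beta^l,\rho_l)$ with $\rho_l = \rho/R^l$. Let $I_l(y) = \int_U \beta^l_y\, \rho_l^{-2}$. Since $n \ge 3$ and $R \ge 2$,
\[
I_{l+1} \le \frac12\, I_l + 2^{-l}\, C j\, h^{n-2}, \quad \text{and hence} \quad I_l \le 2^{-l} \left(I_0 + 2l\, C j\, h^{n-2}\right).
\]
The difference $w^{l+1}_y - w^l_y$ vanishes outside the set $\set{w^l_y \notin N}$, and $\beta^l_y = 1$ on this set. Since $\rho_l \le 1$, it follows that
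\[
\vol\big(U \cap \set{w^l_y \notin N}\big) \le I_l(y), \qquad \norm{w^{l+1}_y - w^l_y}_{W^{1,2}(U)}^2 \le C I_l(y).
\]
Now $I_0$ is bounded on $X$, and $\sum_l I_l^{1/2} \le C\, (I_0 + j\, h^{n-2})^{1/2}$. So $w^l_y$ converges in $W^{1,2}(U)$, uniformly in $y$, to a map $u_y$ that takes values in $N$ a.e.\ and satisfies the stated estimate. Oddness, continuity into $L^2$, and agreement with $w_y$ on $\set{w_y \in N}$ pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:proj} with $X = S^j$, $U = M$, $w = 0$, $\beta = 1$ and $\rho = h = h_0\, j^{-1/n}$. This gives an odd continuous map from $S^j$ into $E^c$, where $c = C \vol(M)\, h^{-2} + C j\, h^{n-2}$. By $(i_1)$ and $(i_4)$,
\begin{equation} \label{eq:upper}
\sup_{j \ge 1}\, \omega_j(M)\, j^{-2/n} < \infty.
\end{equation}
Each $E^c$ has finite index by $(i_2)$, so $\omega_j(M) \to \infty$. This proves $(i)$. Part $(ii)$ follows by applying Proposition \ref{prop:KS} to the critical points given by Theorem \ref{thm:abstract}$(iii)$.
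\end{proof}

\section{Proof of Theorem \ref{thm:weyl}} \label{sec:weyl}

Definition \eqref{eq:omega} and Theorem \ref{thm:abstract} also apply when the domain is a cube with a Riemannian metric, with no boundary condition imposed. Dilating the domain by a factor $r$ multiplies $\omega_j$ by $r^{n-2}$. We write $E(u;A)$ for the energy of $u$ in $A$.

\begin{lemma} \label{lem:LS}
Let $\Omega$ be $M$ or a cube, and let $D_1, \dots, D_m \subset \Omega$ be smoothly embedded cubes with disjoint interiors. Then $\omega_{mj}(\Omega) \ge \sum_q \omega_j(D_q)$.
\end{lemma}

\begin{proof}
Let $c = \sum_q c_q$ with $c_q < \omega_j(D_q)$. The sublevel set $E^c$ over $\Omega$ is the union of the closed sets $\set{u \in E^c : E(u;D_q) \le c_q}$. Restriction to $D_q$ shows that each of them has index at most $j$. So $i(E^c) \le mj$ by $(i_3)$.
\end{proof}

For the sharp upper bound we will cut a family of maps on a Euclidean cube into pieces and reassemble them on $M$. Proposition \ref{prop:proj} multiplies the energy near the cuts by a constant. We must therefore first make this energy small for all members of the family at once. For an orientation preserving diffeomorphism $F$ of $\R^n$, let $K_F = \norm{dF}^2/\det dF$, where $\norm{\cdot}$ is the operator norm. Then
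\begin{equation} \label{eq:K}
K_{F \circ G} \le (K_F \circ G)\, K_G, \qquad E(v \circ F;A) \le \Big(\sup_A K_F\Big)\, E(v;F(A)).
\end{equation}
The next construction uses corrugations in the manner of Nash and Kuiper (see \cite{Ku}).

\begin{lemma} \label{lem:wrinkle}
Let $n \ge 3$, let $\Pi \subset \R^n$ be a finite union of hyperplanes, and let $\eta > 0$. There are a diffeomorphism $F$ of $\R^n$ and $\ell > 0$ such that $|F(x) - x| \le \eta$ and $K_F(x) \le 1 + \eta$ for all $x$, and $K_F(x) \le \eta$ when $\dist(x,\Pi) < \ell$.
\end{lemma}

\begin{proof}
First let $\Pi = \set{x_n = 0}$. Put $\psi = \sin x_1 + \frac18 \sin 8x_2$ and
\begin{align*}
Z_1 & = \psi\, e_n - x_n \nabla \psi,\\
Z_2 & = - \frac{\sin 2x_1 + \cos x_1 \sin 8x_2}{8}\, e_1 - \frac{\sin 16 x_2}{64}\, e_2 + \frac{x_n\, (1 - 2\, |\nabla \psi|^2)}{4}\, e_n.
\end{align*}
Take $\phi \in C_c^\infty(-1,1)$ equal to $1$ near $0$, and let $G(x) = x + \phi(x_n)\, (s Z_1 + s^2 Z_2)$. For small $s > 0$ this is a diffeomorphism with $K_G \le 1 + \eta$. On $\Pi$ the matrix $dZ_1$ is antisymmetric, and
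\[
dZ_1^T\, dZ_1 + dZ_2 + dZ_2^T = \diag\left(\tfrac12 + \nu,\tfrac12,0,\dots,0,\tfrac12\right), \qquad \nu = \tfrac14 \sin x_1 \sin 8x_2.
\]
This matrix is the coefficient of $s^2$ in $dG^T dG$, and there is no term of order $s$. So on $\Pi$,
\[
\norm{dG}^2 = 1 + s^2 \left(\tfrac12 + \nu^+\right) + O(s^3), \qquad \det dG = 1 + s^2 \left(\tfrac34 + \tfrac{\nu}{2}\right) + O(s^3).
\]
Since $|\nu| \le 1/4$, we get $K_G \le 1 - s^2/8 + O(s^3)$ on $\Pi$. Fix $s$ small. By periodicity there are $\gamma, r \in (0,1)$ such that $K_G \le \gamma$ on $\set{|x_n| < r}$.

Let $G_l(x) = r^l\, G(x/r^l)$ and $S_l = \set{|x_n| < r^l}$. Then $G_l$ maps $S_l$ onto itself and is the identity near each point outside $S_l$. Also $K_{G_l} \le \gamma$ on $S_{l+1}$. By \eqref{eq:K}, the map $F = G_0 \circ G_1 \circ \dots \circ G_{m-1}$ satisfies
\[
K_F \le (1 + \eta)\, \gamma^l \ \text{ on } S_l \setminus S_{l+1} \ \ (0 \le l < m), \qquad K_F \le \gamma^m \ \text{ on } S_m,
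\]
and $K_F = 1$ outside $S_0$. Choose $m$ with $\gamma^m \le \eta$. The displacement $F(x) - x$ is bounded, and conjugating by a dilation makes it as small as we wish.

Now let $\Pi = \Pi_1 \cup \dots \cup \Pi_m$. Choose such maps $F_1, \dots, F_m$ for the individual hyperplanes, in this order, with a smaller $\eta'$ and with widths $\ell_1, \dots, \ell_m$. Require that $F_q$ move points by less than $\min_{l < q} \ell_l/(2m)$. If $\dist(x,\Pi_q) < \ell_q/2$, then $F_{q+1} \circ \dots \circ F_m(x)$ is within $\ell_q$ of $\Pi_q$. Hence $F = F_1 \circ \dots \circ F_m$ has $K_F \le \eta'\, (1 + \eta')^{m-1}$ at such points, and $K_F \le (1 + \eta')^m$ everywhere. It moves points by at most $m \eta'$, so it suffices to take $\eta'$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
{\em Step 1: the constant and the lower bound.} Let $Q$ be the unit cube. Dividing it into $l^n$ equal cubes, Lemma \ref{lem:LS} gives $\omega_{l^n j}(Q) \ge l^2\, \omega_j(Q)$. Since $\omega_j$ is nondecreasing in $j$, it follows that
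\begin{equation} \label{eq:a}
\lim_{j \to \infty}\, \omega_j(Q)\, j^{-2/n} = \sup_{j \ge 1}\, \omega_j(Q)\, j^{-2/n} =: a.
\end{equation}
By $(i_2)$ we have $\omega_j(Q) \to \infty$, so $a > 0$.

Let $\eta \in (0,1)$. There are $r \in (0,\eta)$ and disjoint compact sets $D_1, \dots, D_m \subset M$ with the following properties. Their union $M_0$ satisfies $\vol(M \setminus M_0) < \eta$, and each $D_q$ is identified with a closed Euclidean cube $Q_q$ of side $r$ by a diffeomorphism that distorts lengths by a factor of at most $1 + \eta$. To find them, cover almost all of $M$ by finitely many disjoint, nearly isometric charts, and slightly shrink the cubes of a fine grid in each chart. Then $m r^n \to \vol(M)$ as $\eta \to 0$. By Lemma \ref{lem:LS},
\[
\omega_j(M) \ge (1 + \eta)^{-n-2}\, m\, r^{n-2}\, \omega_{\lfloor j/m \rfloor}(Q) \quad \text{for } j \ge m.
\]
Letting $j \to \infty$ and then $\eta \to 0$ gives
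\begin{equation} \label{eq:lower}
\liminf_{j \to \infty}\, \omega_j(M)\, j^{-2/n} \ge a \vol(M)^{(n-2)/n}.
\end{equation}
In view of \eqref{eq:upper}, $a$ is finite.

\medskip

{\em Step 2: a family with little energy near the cuts.} Keep $\eta$ and the cubes fixed. Place $Q_1, \dots, Q_m$ concentrically in distinct cells of a grid of mesh $(1 + \eta)\, r$, inside a cube $\Omega$ of side $(1 + \eta)\, r \lceil m^{1/n} \rceil$. Then $\vol(\Omega) \to \vol(M)$ as $\eta \to 0$.

Apply Lemma \ref{lem:wrinkle}, with $\eta r/4$ in place of $\eta$, to the hyperplanes that contain the faces of the $Q_q$. We may assume that $\ell < \eta r/4$. The open $\ell$-neighborhoods of the $Q_q$ are then disjoint, and $F$ maps their union $\Omega'$ into $\Omega$. Let $T \subset \Omega'$ be the open $\ell$-neighborhood of $\bigcup_q \partial Q_q$.

Define $\xi$ on $M$ as the Euclidean distance to $\partial Q_q$ on $D_q = Q_q$, and as $0$ off $M_0$. It is $(1 + \eta)$-Lipschitz. Let $h = (\eta/j)^{1/n}$, and take $j$ so large that
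\[
h < \min\set{h_0,\ell/8}, \qquad \vol\set{\xi \le h} \le 2\eta.
\]
Put $c = \omega_j(\Omega) + 1$ and let $t \in (0,h/2)$. Take a family on $\Omega$ from Theorem \ref{thm:abstract}$(i)$, with $\sigma$ small in terms of $t$ and $F$, and compose its members with $F$. By \eqref{eq:K}, we get a $j$-complex $X$ and an odd continuous family $v_y \in W^{1,2}(\Omega',\R^L)$, $y \in X$, such that $|v_y| \le \Lambda$ and
\begin{equation} \label{eq:v}
E(v_y;\Omega') \le (1 + \eta)\, c, \qquad E(v_y;T) \le \eta c, \qquad \int_{\Omega'} d_N(v_y)^2 \le t^3.
\end{equation}

\medskip

{\em Step 3: extension across the cuts.} On $M$, set
\[
\rho = \max\set{t,h - \xi/2}, \qquad U = \set{\xi < \ell/2}.
\]
For $x \in Q_q$, let $\bar v_y(x)$ be the average of $v_y$ over the Euclidean ball of radius $\rho(x)$ about $x$. Since $|v_y| \le \Lambda$, we have $|d\bar v_y| \le C/\rho$.

For each $e \in \R^n$ with $|e| \le 1$, the map $x \mapsto x + \rho(x)\, e$ is injective on $\bigcup_q Q_q$, has Jacobian at least $1/2$, and sends $U \cap M_0$ into $T$. Write $\bar v_y(x)$ as the average over such $e$ of $v_y(x + \rho(x)\, e)$. Differentiating this average, and also integrating $dv_y$ along the segments from $x$ to $x + \rho(x)\, e$, we obtain
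\begin{equation} \label{eq:moll}
\int_{U \cap M_0} \left(|d\bar v_y|^2 + \frac{|\bar v_y - v_y|^2}{\rho^2}\right) \le C E(v_y;T) \le C \eta c.
\end{equation}

Let $z_y = \min\set{1,\xi/h}\, \bar v_y$ on $M_0$ and $z_y = 0$ elsewhere, and put
\[
w_y = \pi_\delta(z_y), \qquad \beta_y = \min\set{1,d_N(z_y)^2/\delta^2}.
\]
Then $|dw_y| \le C/\rho$, and $w_y \in N$ wherever $d_N(z_y) < \delta$. So $(w,\beta,\rho/C)$ is admissible for some $C \ge 1$.

On $\set{\xi \le h}$ we have $\rho \ge h/2$. On $\set{\xi > h}$ we have $z_y = \bar v_y$, and hence
\begin{equation} \label{eq:beta}
|dw_y| \le C\, |d\bar v_y|, \qquad \delta^2 \beta_y \le d_N(z_y)^2 \le 2\, |\bar v_y - v_y|^2 + 2\, d_N(v_y)^2.
\end{equation}
By \eqref{eq:v}--\eqref{eq:beta} and $\rho \ge t$, the family $u_y \in W^{1,2}(U,N)$ given by Proposition \ref{prop:proj} satisfies
\begin{equation} \label{eq:u}
E(u_y;U) \le C \left(\eta c + t + \eta\, h^{-2} + j\, h^{n-2}\right) = C \left(\eta c + t + 2\, \eta^{1-2/n}\, j^{2/n}\right).
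\end{equation}

\medskip

{\em Step 4: gluing.} On the band $S = \set{\ell/4 < \xi < \ell/2}$ we have $\rho = t$ and $z_y = \bar v_y$. Since $u_y = w_y$ unless $\beta_y = 1$, we have $|u_y - w_y|^2 \le C \beta_y$. Since $\pi_\delta$ is Lipschitz and fixes $N$, we have $|w_y - z_y| \le C d_N(z_y)$. So \eqref{eq:v}--\eqref{eq:beta} give
\begin{equation} \label{eq:band}
\int_S |u_y - v_y|^2 \le C \left(t^2 \eta c + t^3\right).
\end{equation}
Let $\theta = \min\set{1,(2 - 4\xi/\ell)^+}$, and define
\[
\hat u_y = \theta\, u_y + (1 - \theta)\, v_y \in W^{1,2}(M,\R^L).
\]
This family is odd and continuous into $L^2$. It equals $u_y$ on $\set{\xi \le \ell/4}$ and $v_y$ off $U$, and $d_N(\hat u_y) \le |u_y - v_y|$ on $S$. Therefore $V(\hat u_y) \to 0$ as $t \to 0$, uniformly in $y$. Moreover,
\[
E(\hat u_y) \le (1 + \eta)^{n+3}\, c + C E(u_y;U) + C \eta c + \frac{C}{\ell^2} \int_S |u_y - v_y|^2.
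\]
Insert \eqref{eq:u} and \eqref{eq:band}, and let $t \to 0$. Theorem \ref{thm:abstract}$(ii)$ gives
\[
\omega_j(M) \le (1 + C \eta)\, \big(\omega_j(\Omega) + 1\big) + C \eta^{1-2/n}\, j^{2/n}
\]
for all large $j$. By \eqref{eq:a} and scaling,
\[
\limsup_{j \to \infty}\, \omega_j(M)\, j^{-2/n} \le (1 + C \eta)\, a \vol(\Omega)^{(n-2)/n} + C \eta^{1-2/n}.
\]
Since $C$ does not depend on $\eta$, letting $\eta \to 0$ and using \eqref{eq:lower} proves the theorem with $a(n,N) = a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $k \ge 3$ the sphere $S^k$ satisfies \eqref{eq:nostable} and \eqref{eq:N}. The maps $u_j$ of Theorem \ref{thm:main} have energies $\omega_j(M) \to \infty$, and $\omega_{j+1}(M)/\omega_j(M) \to 1$ by Theorem \ref{thm:weyl}. They are stationary and locally stable, so \cite{LW} gives the bound on their singular sets.
\end{proof}

\end{document}
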